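\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Max}{Max}
\DeclareMathOperator{\cd}{cd}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\begin{document}

\title[Galaxies with affine pieces]{Galaxies with affine pieces, and Stein projections of degenerating Calabi-Yau varieties}
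\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Odaka's galaxy of a degenerating Calabi-Yau $n$-fold contains an open Calabi-Yau variety over each rational point of the essential skeleton $B$. We construct a galaxy with such a variety over every point of $B$, all of them of cohomological dimension at most $n-\dim B$. This bound is optimal. For maximal degenerations all the pieces are affine, and the associated non-archimedean SYZ fibration is a Stein map in the sense of Kontsevich and Soibelman.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be the generic fiber of a family of $n$-dimensional projective klt Calabi-Yau varieties over a punctured curve germ. Let $B$ be its essential skeleton, and put $d=\dim B$.

Odaka \cite[Theorem 1.2]{Od} takes a projective limit of dlt minimal models of $X$ along more and more ramified base changes. Its central fiber $X_\infty$ is called a \emph{galaxy}. He obtains continuous surjections
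\[
X^{ad}_{k((t^{\Q}))}\longrightarrow X_\infty\xrightarrow{\ f_{tr}\ }B,
\]
and he shows that the fiber of $f_{tr}$ over a rational point $b$ contains a dense open Calabi-Yau variety $U(b)$. Only the crepant birational class of $U(b)$ is controlled there. We control the varieties $U(b)$ themselves, all at once.

\subsection{Summary of the results}

\begin{Ex}
For a Tate curve, the pieces over rational points are copies of $\mathbb{G}_m$. For K3 surfaces the choice of galaxy matters. If a Kulikov model of type III has a complete curve in its central fiber that misses the double curves, then every galaxy built on it has a non-affine piece.
\end{Ex}

We write $\cd U$ for the coherent cohomological dimension of a variety $U$. It is zero exactly when $U$ is affine.

\begin{Thm}[cf.\ \S\ref{sec.gal}]\label{main}
Let $L$ be an ample line bundle on $X$. There is a galaxy model of $X$, whose dlt approximation models carry ample $\Q$-line bundles extending $L$, with the following properties.
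\begin{enumerate}
\item For \textbf{every} $b\in B$, the fiber $f_{tr}^{-1}(b)$ is irreducible. It contains an open klt log Calabi-Yau variety $U(b)$ of dimension $n-r(b)$ as a dense open subset. Here $r(b)+1$ is the rational rank of the valuation $b$.
\item For every $b\in B$ we have
\[
\cd U(b)\le n-d.
\]
In particular, if $d=n$, then \textbf{all the $U(b)$ are affine}.
\item If $d=n$, the induced retraction $\rho\colon X^{an}\to B$ of the Berkovich space is \textbf{Stein}. More precisely, every fiber of $\rho$ is affinoid, and every $b$ has a basis of open neighborhoods whose preimages are closed subvarieties of open polydiscs.
\end{enumerate}
\end{Thm}

The main work is the construction of the first model of the tower.

\begin{Thm}[cf.\ \S\ref{sec.ind}]\label{finite}
After a finite base change, $X$ has a dlt minimal model with an ample $\Q$-line bundle extending $L$, such that the central fiber is reduced, its components are $\Q$-Cartier, and each of its open strata has cohomological dimension at most $n-d$.
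\end{Thm}

\begin{Cor}\label{cor}
If $d=n$, then $R^q\rho_*\mathcal F=0$ for all $q>0$ and all coherent sheaves $\mathcal F$ on $X^{an}$. Hence $H^*(X^{an},\mathcal F)=H^*(B,\rho_*\mathcal F)$.
\end{Cor}

These statements are sharp for every $X$. The minimal strata of any dlt minimal model are projective of dimension $n-d$, so the bound $n-d$ cannot be lowered. If $d<n$, there is no Stein map $X^{an}\to B$ at all, since $H^n(X,\omega_X)\neq0$. We do not claim that our galaxy is canonical.

\subsubsection*{Contents of \S\ref{sec.basic} and \S\ref{sec.multi}}
After preliminaries, we construct log canonical models whose components carry actions of $d$-dimensional tori. Their strata satisfy the required bound, but the models need not be dlt.

\subsubsection*{Contents of \S\ref{sec.ind} and \S\ref{sec.gal}}
An arbitrary dlt modification may destroy the bound. We keep the part of a modification that lies at the maxima of a concave function on $B$, where the bound survives. We replace the rest by new components with torus actions. After at most $d$ rounds nothing is left to replace. The galaxy is then obtained by subdividing.

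\subsection{Some background}

The skeleton and Stein projections were introduced by Kontsevich and Soibelman \cite[\S6.6, \S4.3]{KS}, who expected maximal degenerations to have such projections. The point of the condition is that $X^{an}$ can then be recovered from the sheaf $\rho_*\OO$ on $B$.

Nicaise and Xu \cite{NX} identified $B$ with the dual complex of a dlt minimal model. For smooth maximally degenerate $X$, Nicaise, Xu and Yu \cite[Theorem 6.1]{NXY} proved that a reduced such model with $\Q$-Cartier components gives an affinoid torus fibration outside codimension two. Our $\rho$ is one of their retractions. Theorem \ref{main}(3) describes it over the discriminant as well.

For a single log Calabi-Yau pair, Koll\'ar and Xu \cite[Theorem 49]{KX} found a crepant model whose interior is affine over a projective base dominated by all lc centers. Theorem \ref{finite} is a counterpart for all strata of a degeneration simultaneously.

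The families in \S\ref{sec.family} are a version of the multi-degenerations which Blum and Liu \cite{BL} use to construct valuatively independent bases. The idea of exploiting their flatness is theirs. We need a relative form, so we include a proof.

\subsection{Notation and conventions}

The field $k$ is algebraically closed of characteristic $0$. Let $R$ be the local ring of a smooth $k$-curve at a closed point, with uniformizer $t$ and fraction field $K$. Put $R_N=R[t^{1/N}]$. The $K$-variety $X$ is projective, geometrically integral and klt, with $K_X\sim_\Q0$. We put
\[
e=n-d.
\]
All models are taken over $R_N$ for a sufficiently divisible $N$, which we enlarge without comment. Valuations are normalized by $v(t)=1$.

\section{Basics of minimal models}\label{sec.basic}

\subsection{Cells and sources}

A \emph{minimal model} is a normal projective model $\X$ of $X$ such that $\X_0$ is reduced, $(\X,\X_0)$ is lc, and $K_\X\sim_\Q0$. These conditions are stable under base change. One pluricanonical form $\omega$ generates the corresponding relative pluricanonical sheaf of every minimal model. The skeleton $B$ is their common set of normalized lc places. A normal projective model with reduced central fiber is minimal exactly when its components belong to $B$.

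The valuations $v$ of the components $E_v$ are the \emph{vertices} of $\X$. For an lc center $Z$, let $Z^\circ$ be $Z$ minus all smaller lc centers, and put $U(v)=E_v^\circ$. The \emph{cell} of $Z$ is
\[
\sigma_Z=\{v\in B\mid \text{the center of $v$ on $\X$ contains }Z\}.
\]
Its subset $\sigma_Z^\circ$ consists of the valuations with center equal to $Z$. A vertical $\Q$-Cartier $\Q$-divisor $D$ is identified with its function $\nu\mapsto\nu(D)$ on valuations.

We use the following known facts.

\begin{itemize}
\item[(F1)] An intersection of lc centers is a union of lc centers, and $Z^\circ$ is normal. Let $(\bar E_v,D_v)$ be the normalization of $E_v$ with its different. Images and preimages of lc centers under $\bar E_v\to\X$ are unions of lc centers, and $U(v)$ is the klt locus of $(\bar E_v,D_v)$. See \cite[Chapter 4]{Kol13}. The lc places of $(\bar E_v,D_v)$ correspond to the tangent directions of $B$ at $v$.

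\item[(F2)] A \emph{source} of $Z$ is a minimal stratum of a dlt modification that dominates $Z$. Every stratum whose image contains $Z$ contains a source. All sources are crepant birational over $Z$, and they may be computed on $(\bar E_v,D_v)$ if $Z\subset E_v$. See \cite{Kol11}. Consequently $\sigma_Z$ is a polyhedron of pure dimension $n-\dim(\text{source})\le n-\dim Z$, and $Z\subsetneq Z'$ implies $\dim\sigma_Z>\dim\sigma_{Z'}$. In the same way $B$ has pure dimension $d$.

\item[(F3)] Let $(Y,\sum H_i)$ be lc with $\Q$-Cartier $H_i$. Each component of an intersection of $a$ of the $H_i$ has codimension $a$. Generically along it, the pair is an abelian quotient of an snc pair, and it is snc if the $H_i$ are Cartier. See \cite[18.22]{K92} and \cite[Proposition 34]{dFKX}.

\item[(F4)] (Izumi's inequality \cite{Rees}.) Let $\OO$ be a normal local domain, essentially of finite type over $k$. Let $u,v$ be divisorial valuations, nonnegative on $\OO$, with $v$ centered at the closed point. Then $u\le Cv$ on $\OO$ for some constant $C$.
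\end{itemize}

\subsection{Envelopes}\label{sec.env}

We treat two cases together.
\begin{itemize}
\item \emph{Absolute case:} $V=\Spec R_N$ and $\RR_m=H^0(X,mL)$. A rational trivialization of $L$ defines $v(s)$ for $s\in\RR_m$.
\item \emph{Relative case:} $V$ is a minimal model, or a localization of one, and $\RR_m=\OO_V[1/t]$ for all $m\ge0$.
\end{itemize}
Let $S\subset B(\Q)$ be finite and nonempty. In the relative case, assume that $S$ contains the vertices of $V$. For $p\in\Q^S$ put
\[
F^p\RR_m=\{s\in\RR_m\mid v(s)\ge p_v\text{ for all }v\in S\}.
\]
Over an open subset of $V$, only the $v$ whose centers meet that subset impose conditions. Let
\[
\A=\Spec R_N[x_v\mid v\in S]/\bigl(\textstyle\prod x_v-t^{1/N}\bigr).
\]
Let $A_S\subset\bigoplus_m\RR_m\otimes\OO(\A)$ be the graded algebra spanned by the elements
\[
\tilde s=s\,x^{-Np},\qquad s\in F^p\RR_m,\quad p\in\tfrac1N\Z^S.
\]
The \emph{weight} of $\tilde s$ is $(m,p)$, with $p$ taken modulo $(1,\dots,1)$. If $S\subset S'$, then inverting the $x_u$ with $u\notin S$ turns $A_{S'}$ into a Laurent polynomial ring over $A_S$.

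\begin{Lem}\label{env}
The $\OO_V$-algebra $A_S$ is normal and finitely generated. For $p\in\Q^S$, the \emph{envelope} $\X_p=\Proj_V\bigoplus_mF^{mp}\RR_m$ is a minimal model whose vertices lie in $S$.
\end{Lem}

\begin{proof}
By semistable reduction and the MMP, a small $\Q$-factorialization of $X$ has a $\Q$-factorial minimal model $\W\to V$ whose vertices include $S$. By the remark above, we may assume that $S$ is the set of all its vertices. Then $A_S$ is a multisection ring on the klt variety $\W$, so it is normal. Since $K_\W\sim_\Q0$, the multisection ring of finitely many divisors that are big over $V$ is finitely generated \cite[Corollary 1.1.9]{BCHM}. This settles the relative case, where every divisor is big.

In the absolute case, fix an ample $\HH$ on $\W$ and take $0\neq s\in\RR_m$. The horizontal part of its divisor has degree between $0$ and $mL\cdot\HH^{n-1}$ on each $E_v$. The kernel of the matrix $(E_u\cdot E_v\cdot\HH^{n-1})$ is spanned by $(1,\dots,1)$. Hence $|u(s)-v(s)|\le Cm$ for $u,v\in S$. So $A_S$ is generated by the $x_v$ and by the subring where $|p_u-p_v|\le Cm$, and \cite{BCHM} applies to that subring.

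The ring of $\X_p$ is therefore finitely generated. It is cut out in $\bigoplus\RR_m$ by the valuations in $S$, which gives the last assertion.
\end{proof}

A \emph{modification} is a morphism $\X'\to\X$ of minimal models for which there is a vertical divisor $G$ with $-G$ relatively ample. We call the function $g$ of such a $G$ a \emph{polarization}. We write $\RR^g$ for the relative section ring of $-G$. Thus $g(\nu)=\min\nu(s)/m$, where $s$ runs over $\RR^g_m$ near the center of $\nu$. Relative envelopes are modifications.

\subsection{Good models}\label{sec.good}

A minimal model is \emph{good} if its components are $\Q$-Cartier and each lc center is a component of an intersection of components. By (F3), the model is then toroidal at the generic points of lc centers, and the cells are simplices.

Let $\X$ be good. Take a subdivision of $B$ given by a rational piecewise affine function $g$ that is concave on each simplex. Local equations of multiples of the components map $\X$ locally to an affine space. The normalized pullbacks of the toric modifications defined by $g$ glue to a model $\X'\to\X$ with polarization $g$.

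By (F3), the preimage of each toric orbit has the expected codimension. So every new divisor lies over the generic point of an lc center, and $\X'$ is minimal. Its cells are those of the subdivision, and each of its open strata lies over an open stratum of $\X$. It is good if the subdivision is simplicial. We call $\X'$ a \emph{subdivision} of $\X$. By \cite[Chapter III]{KKMS}, some subdivision is snc at the generic points of all lc centers, and hence dlt.

\begin{Lem}\label{good}
Let $\X$ be a minimal model.
\begin{enumerate}
\item If an ideal $\mathfrak a\subset\OO_\X$ contains a power of $t$, then some modification has a polarization equal to $v\mapsto v(\mathfrak a)$ on $B$.
\item There is a good modification of $\X$ whose cells form a simplicial complex and whose vertices include any given finite subset of $B(\Q)$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Subdivide the triangulation given by a dlt modification so that $v(\mathfrak a)$ is affine on each simplex. Let $S$ be the set of vertices and put $p_v=v(\mathfrak a)$. The polarization of $\X_p$ is at most $v(\mathfrak a)$, because $\mathfrak a^m\subset F^{mp}$. It is at least $v(\mathfrak a)$ on $B$, because $v\mapsto v(s)$ is concave on simplices.

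(2) Write the local coordinates at the strata of a dlt modification as quotients of regular functions $a$ on $\X$. Extend the ideals $(a,t^M)$, $M\gg0$, to $\X$ and apply (1) to them successively. We obtain a modification on which the vertical $\Q$-Cartier divisors map $B$ to a vector space with finite fibers. Successive envelopes $\Proj\bigoplus_m\OO(-mE_v)$ are small and make all components $\Q$-Cartier.

Now let an lc center $Z$ lie in exactly $a$ components, and let $Z_1\supset Z$ be a component of their intersection. Then $\dim\sigma_Z\le a-1=\dim\sigma_{Z_1}$, so $Z=Z_1$ by (F2). The model is thus good, and a subdivision finishes the proof.
\end{proof}

\subsection{The property to be propagated}

\begin{Def}
An lc center $Z$ of $\X$ is \emph{$e$-affine} if there are an ample line bundle $\HH$ on $\X$, a finite surjection $\tilde Z\to Z$ from a normal variety, and $e+1$ sections of $\HH|_{\tilde Z}$ whose common zero set is the preimage of $Z\setminus Z^\circ$.
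\end{Def}

A finite cover of $Z^\circ$ is then a union of $e+1$ affine open sets. Finite surjections preserve cohomological dimension \cite[Proposition 1.1]{Har}, so $\cd Z^\circ\le e$.

\begin{Lem}\label{flat}
Let $f\colon\X'\to\X$ be a modification, $Z'$ an lc center, and $Z=f(Z')$. Assume that $f(Z'^\circ)\subset Z^\circ$. Assume also that some $f$-ample vertical divisor $D$ is nonnegative on $\sigma_Z$, with zero set $\sigma_{Z'}$ there. If $Z$ is $e$-affine, then so is $Z'$.
\end{Lem}

\begin{proof}
The divisor $D$ is effective over a neighborhood of $Z^\circ$. Its support does not contain $Z'$. It contains each smaller lc center of $Z'$ that dominates $Z$, because the cell of such a center is larger than $\sigma_{Z'}$. By (F1),
\[
Z'^\circ=\bigl(Z'\cap f^{-1}(Z^\circ)\bigr)\setminus\Supp D.
\]
We may take $D$ Cartier, with canonical rational section $1_D$. Let $s_0,\dots,s_e$ be the given sections on $\tilde Z$. For $a\gg0$, the bundle $f^*\HH^a(D)$ is ample. The sections $s_i^a1_D$, on the normalization of a dominant component of $Z'\times_Z\tilde Z$, are regular and have the required zero set.
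\end{proof}

In particular, if all lc centers of a good model are $e$-affine, then the same holds for its subdivisions. Indeed, take for $D$ a supporting affine function on $\sigma_Z$ minus $g$.

\section{Multi-degenerations and torus actions}\label{sec.multi}

\subsection{The family}\label{sec.family}

In the setting of \S\ref{sec.env}, put $Y=\Proj_VA_S$ and $H_v=\{x_v=0\}$. The torus $T=\{\prod x_v=1\}$ acts on $Y\to\A$. For $\emptyset\ne I\subset S$, let $Y_I$ be the fiber over the point where $x_v=0$ for $v\in I$ and $x_v=1$ otherwise. We call $Y_S$ the central fiber.

\begin{Lem}[cf.\ \cite{BL}]
The pair $(Y,\sum H_v)$ is lc, and $\omega$ generates the relative pluricanonical sheaf of $Y\to\A$. This morphism is flat, with reduced Cohen-Macaulay fibers.
\end{Lem}

\begin{proof}
Over $t\ne0$, the variety $Y$ is the product of the generic fiber with $T$. The ring $A_S/(x_v)$ is a domain, because $v$ is a valuation. Generically along $H_v$, the variety $Y$ is the product of a torus with a model having the vertex $v$. So $\omega$ is a generator in codimension one.

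Log discrepancies of $(Y,\sum H_v)$ are therefore computed by the same form as those of the lc pair $(\W,\W_0)\times(\bar T,\partial\bar T)$, where $\bar T$ is a toric compactification. Hence $(Y,\sum H_v)$ is lc. It follows that $Y$ is klt, and thus Cohen-Macaulay. By (F3) and $T$-equivariance, the fibers have the expected dimension and are generically smooth. The remaining claims follow.
\end{proof}

In particular, pulling back by $x_v\mapsto x_v^a$ preserves normality. So enlarging $N$ replaces $Y$ by such a pullback, and it does not change the fibers $Y_I$.

For $y\in Y$, let $\Pi(y)$ be the cone generated by the weights of the elements that do not vanish at $y$. These cones are rational polyhedral, and there are finitely many of them. For a component $C$ of $Y_I$, let $\Pi_C$ be the cone of its generic point. The \emph{rank} of a component $C$ of $Y_S$ is the dimension of a general $T$-orbit in $C$. It equals $\dim\Pi_C-1$.

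Let $\triangle_S$ be the standard simplex in $\R^S$, with vertices $e_v$. The $x_v$ are regular parameters at the generic point of a component $C$ of $Y_S$. For $\lambda\in\triangle_S$, let $\nu_\lambda$ be the monomial valuation there with $\nu_\lambda(x_v)=\lambda_v/N$. It is an lc place, so it restricts to a point $\gamma_C(\lambda)\in B$. The map $\gamma_C$ is continuous, and $\gamma_C(e_v)=v$. If $s\in F^p\RR_m$, $\theta\in F^{p'}\RR_m$ and $\tilde\theta|_C\neq0$, then
\begin{equation}\label{conc}
\gamma_C(\lambda)(s/\theta)=\langle\lambda,p-p'\rangle+\nu_\lambda(\tilde s/\tilde\theta)\quad\text{is concave in }\lambda.
\end{equation}

Let $\pi\colon B\to\R^J$ be given by finitely many vertical $\Q$-Cartier divisors on $\X$. For a function $g$ and $\eta\in\R^J$, put
\[
\Max(g,Z,\eta)=\{\text{points of $\sigma_Z$ at which $g-\langle\eta,\pi\rangle$ is maximal}\}.
\]

\begin{Lem}\label{localmax}
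Let $g$ be a polarization of a modification of $\X$. Suppose that a rational point $b\in\sigma_Z$ is a local maximum of $g$ on $\sigma_Z\cap\pi^{-1}(\pi(b))$. Then $b\in\Max(g,Z,\eta)$ for some $\eta$.
\end{Lem}

\begin{proof}
Localize $\X$ at the generic point of $Z$, and take $S\subset\sigma_Z$ containing two given rational points. The weight zero part of the ideal $(x_v)_{v\in S}$ consists of functions vanishing on $Z$, so $Y_S\neq\emptyset$. By \eqref{conc}, $\gamma_C$ joins the two points by a path in $\sigma_Z$ along which $g$ is concave and $\pi$ is affine.

So $b$ is a global maximum on its fiber. Moreover, the polyhedron $\{(\pi(v),a)\mid v\in\sigma_Z,\ a\le g(v)\}$ is convex. Take a non-vertical supporting hyperplane at $(\pi(b),g(b))$.
\end{proof}

\subsection{Rich sets of valuations}

In this subsection $V$ is local. Either $V=\Spec R_N$ and $\sigma=\sigma^\circ=B$, or $V$ is the localization of $\X$ at the generic point of $Z$ and $\sigma=\sigma_Z$. We consider finite sets $S\subset\sigma(\Q)$ that meet $\sigma^\circ$ and contain the vertices of $V$. Then $Y_S$ lies over the closed point of $V$. We call $S$ \emph{rich} if every component of $Y_S$ has rank at least $\dim\sigma$.

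\begin{Prop}\label{rich}
Rich sets exist, and finite supersets of rich sets are rich.
\end{Prop}

\begin{proof}
\step{Step 1. A chain of components.}
Let $S\subset S'$, and let $C'$ be a component of the central fiber for $S'$. It lies in a unique component of $\{x_v=0\mid v\in S\}$, which comes from a component $C$ of the central fiber for $S$. A section that is nonzero on $C'$ is nonzero on $C$. The torus of $S$ fixes the normal coordinates $x_u$ with $u\notin S$, so its general orbits on $C$ and on $C'$ have the same dimension. Hence $\Pi_{C'}$ projects onto a subcone of $\Pi_C$ of full dimension. This proves the second claim.

Suppose that no set is rich. Exhaust $\sigma(\Q)$ by sets $S_1\subset S_2\subset\cdots$. K\"onig's lemma gives compatible components $C_j$ of rank less than $\dim\sigma$. We may assume that all have the same rank $\mu$. Their cones $\Pi_j$ then form a decreasing sequence of full-dimensional cones in one space of dimension $\mu+1$.

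Choose $0\ne z_0\in\bigcap\Pi_j$, pass to the quotient by $z_0$, and repeat. This gives a basis $z_0,\dots,z_\mu$ such that, for each $j$ and all small $\epsilon>0$,
\[
q_i(\epsilon)=z_0+\epsilon z_1+\dots+\epsilon^iz_i\in\Pi_j.
\]
Let $\Phi^i_j$ be the face of $\Pi_j$ containing these points in its relative interior. Let $\Phi_j^{-1}$ be the minimal face. These faces increase with $i$, and $\Phi^\mu_j=\Pi_j$.

\step{Step 2. Local rings.}
Put
\[
\OO^i_j=\{s/\theta\mid \tilde s,\tilde\theta\in A_{S_j}\text{ have the same $(m,p)$, of weight in }\Phi^i_j,\ \tilde\theta|_{C_j}\ne0\}.
\]
For $i=-1$ this is the local ring of $V$. Otherwise it is the local ring of an envelope at the center of $\gamma_{C_j}(\lambda)$, for any interior $\lambda$. That center is an lc center. Let $\kappa^i_j$ be the residue field.

For $l\ge j$ we have $\OO^i_l\subset\OO^i_j$. So elements whose residues are algebraically independent over $k$ in $\kappa^i_l$ have independent residues in $\kappa_j^i$. Fix $j$ so large that the transcendence degree of $\kappa^i_l$ is constant for $l\ge j$, for every $i$.

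We now drop the index $j$ from $\Phi$, $\OO$ and $\kappa$. Let $\sigma^i$ be the cell of $\OO^i$, with $\sigma^{-1}=\sigma$. The field $\kappa^\mu$ has transcendence degree $n-\mu$, so $\dim\sigma^\mu\le\mu<\dim\sigma$ by (F2). Fix $i\ge0$ with
\[
\dim\sigma^i<\dim\sigma^{i-1}.
\]
Put $b=\gamma_{C_j}(\lambda)$ for a rational interior $\lambda$. Choose $\zeta=s_0/\theta_0$ in the maximal ideal of $\OO^i$ that vanishes on no larger lc center. On $\sigma^i$, we have $v(\zeta)>0$ exactly for $v\in(\sigma^i)^\circ$. Fix homogeneous generators of $A_{S_j}$, including $\tilde\theta_0$.

The cell $\sigma^{i-1}$ is pure-dimensional. So it contains a rational segment $v_a=b+au$, $0\le a\le a_0$, that meets $\sigma^i$ only in $b$. We take the segment inside a simplex of a dlt model with vertex $b$, and so short that the values of the fixed generators are affine on it. The direction $u$ is a divisorial valuation of $k(E_b)\supset\kappa^i$, and it is trivial on $\kappa^{i-1}$.

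\step{Step 3. An estimate independent of $l$.}
Let $\ell\ge0$ be a linear form on $\Phi^i$ that vanishes exactly on $\Phi^{i-1}$. Suppose that $\theta,\theta'$ have the same $(m,p)$, of weight $q\in\Phi^i\setminus\Phi^{i-1}$, and are nonzero on $C_j$. Suppose that $\theta'$ is a monomial in the generators. We claim that
\begin{equation}\label{lip}
v_a(\theta/\theta')\le c_1\,a\,\ell(q),
\end{equation}
with $c_1$ independent of $q,\theta,\theta'$.

On $C_j$, the section $\theta$ is a combination of monomials of weight $q$. Each of them has $O(\ell(q))$ factors with weight outside $\Phi^{i-1}$. After division by $\theta'$, each becomes an element of $\kappa^{i-1}$ times a Laurent monomial of weight zero and length $O(\ell(q))$. So the residue $\bar h\in\kappa^i$ of $\theta/\theta'$ is a polynomial over $\kappa^{i-1}$, of degree $O(\ell(q))$, in finitely many fixed elements. Orders of vanishing along a fixed divisor grow at most linearly with the degree. Hence $u(\bar h)\le c_1\ell(q)$. Finally, $a\mapsto v_a(\theta/\theta')$ is concave, vanishes at $0$, and has initial slope $u(\bar h)$. This proves \eqref{lip}.

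Let $q^0$ be the weight of $\theta_0$. Every facet form of $\Phi^i$ is at least a positive constant times $\epsilon^i$ at $q_i(\epsilon)$, while $\ell(q_i(\epsilon))=\epsilon^i\ell(z_i)>0$. So there is $c_0>0$ such that
\begin{equation}\label{room}
q-c_0\ell(q)q^0\in\Phi^i
\end{equation}
for all small $\epsilon$ and all $q\in\Phi^i$ close enough to $q_i(\epsilon)$. Since $b(\zeta)>0$, we can fix a rational $a>0$ such that $v=v_a$ satisfies $c_0v(\zeta)>c_1a$.

Now choose $l$ with $b,v\in S_l$. Choose a rational $q\in\Phi^i_l$ satisfying \eqref{room}, with $\ell(q)>0$. After scaling $q$, there is a section $\theta$ of weight $q$ that is nonzero on $C_l$. There is also a monomial $\theta'$ as above that is divisible by $\theta_0^{c_0\ell(q)}$. Then $s=\theta'\zeta^{c_0\ell(q)}$ belongs to $\RR_m$. By \eqref{lip},
\[
b(s/\theta)>0,\qquad v(s/\theta)\ge\ell(q)\bigl(c_0v(\zeta)-c_1a\bigr)>0.
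\]

\step{Step 4. The contradiction.}
Let $\gamma$ be the restriction of $\gamma_{C_l}$ to the edge $[e_b,e_v]$. By \eqref{conc}, $s/\theta$ has positive value all along $\gamma$. On $\sigma^i$ this value is a multiple of the value of $\zeta$, because $\theta/\theta'$ is a unit of $\OO^i$. So $\gamma$ meets $\sigma^i$ only in $(\sigma^i)^\circ$.

We show that the closed set $\gamma^{-1}(\sigma^i)$ is also open. Lift a transcendence basis of $\kappa^i_l$ over $k$ to a tuple $y$ in $\OO^i_l$. Every point of $\gamma$ is trivial on $k(y)$, and $\kappa^i$ is algebraic over the residues of $y$.

Let $Z^i$ be the lc center with local ring $\OO^i$. Choose a function $h$ that is regular at the generic points of all lc centers, is nonzero on $Z^i$, and vanishes on the smaller lc centers in $Z^i$. There is a polynomial $P$ with $P(y,0)\ne0$ such that $P(y,h)$ lies in the maximal ideal of $\OO^i$.

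Let $w$ be a point of $\gamma$ close to a point of $(\sigma^i)^\circ$. Then the center of $w$ lies in $Z^i$, and $w(P(y,h))>0$. If $w\notin\sigma^i$, then $w(h)>0$, so $w(P(y,h))=w(P(y,0))=0$. This is impossible, which proves openness.

Thus all of $\gamma$ lies in $\sigma^i$, contrary to $v\notin\sigma^i$.
\end{proof}

\subsection{Components of toric type}

\begin{Def}
A component $E_w$ is \emph{of toric type} if a $d$-dimensional torus acts on $U(w)$, preserving the residue of $\omega$, with finite stabilizers and with a projective geometric quotient. Quotient maps are understood to be affine.
\end{Def}

Birationally, an invariant form is the product of the logarithmic volume form of the torus and a form on the quotient. We give the quotient the effective boundary defined by the latter form. The \emph{toric valuations}, given by real cocharacters, are always lc places.

\begin{Lem}\label{toric}
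Let $Z$ be an lc center contained in a component of toric type.
\begin{enumerate}
\item $Z$ is $e$-affine.
\item A torus $T'$ of dimension $d-\dim\sigma_Z$ acts on a finite normal cover $\tilde Z^\circ$ of $Z^\circ$, with finite stabilizers and projective quotient. The source of $Z$ is crepant birational over $Z$ to a klt pair $Q_0$ with a $T'$-action that preserves its form, and with an equivariant projective morphism $Q_0\to\tilde Z^\circ$.
\end{enumerate}
\end{Lem}

\begin{proof}
Write $U=U(w)$ and $\bar E=\bar E_w$, and let $T_w$ be the torus. The pair $U/T_w$ is projective and klt, so the lc places of $(\bar E,D_w)$ are exactly the toric valuations. In particular, the prime divisors outside $U$ define invariant valuations. Every divisor on $U$ is linearly equivalent to an invariant one. So $T_w$ acts on the section ring of the pullback of an ample bundle from $\X$, and hence on $\bar E$.

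Let $P$ be the weight polytope. Each face $F$ of $P$ defines a normal invariant subvariety $\bar E_F$, and the lc centers are the $\bar E_F$ for the proper faces. So $U$ is the union of the semistable loci of the interior weights. Each of these loci has a projective quotient that is open in $U/T_w$, so each equals $U$. Thus every orbit in $U$ has weight polytope $P$.

Let $T_F$ be the largest subtorus acting trivially on $\bar E_F$. Taking limits gives a morphism $U\to\bar E_F$. The points of its image have weight polytope $F$, so they are stable for $T'=T_w/T_F$ and every weight interior to $F$. Since $U/T_w$ is projective, the image is the whole semistable locus of each such weight. So the image is $\bar E_F^\circ$, its quotient is projective of dimension at most $e$, and $U/T_F\to\bar E_F^\circ$ is projective.

Choose $F$ such that $\bar E_F$ maps onto $Z$, and put $\tilde Z=\bar E_F$. By (F1), the preimage of $Z^\circ$ is $\bar E^\circ_F$. Then $e+1$ general sections of a large multiple of an interior weight of $F$ prove (1).

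The lc places centered at $\bar E_F$ fill an open cone of cocharacters of $T_F$. By (F2), $Q_0=U/T_F$ represents the source, and $\dim\sigma_Z=\dim T_F$. This proves (2).
\end{proof}

\subsection{Models from the family}

We return to a global $V$. Let $\Lambda$ be a nonempty finite set of pairs $(\lambda,h)\in\triangle_S(\Q)\times\Q$. In the relative case, we require a pair with $\lambda=e_v$ for each vertex $v$ of $V$. Put
\[
\Omega=\{p\mid\langle\lambda,p\rangle\ge h\text{ for all }(\lambda,h)\in\Lambda\},\qquad
\RR^\Lambda_m=\sum_{p\in\Omega}F^{mp}\RR_m.
\]
We use only sufficiently large and divisible $m$.

\begin{Lem}\label{model}
The scheme $\X^\Lambda=\Proj_V\RR^\Lambda$ is an envelope. Each of its vertices $w$ comes from a pair $(\lambda,h)\in\Lambda$ and a component $C$ of $Y_{\Supp\lambda}$, in the following sense. The homogeneous coordinate ring of $E_w$ is spanned by the restrictions to $C$ of the sections
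\begin{equation}\label{tight}
s\in F^{mp}\RR_m,\qquad p\in\Omega,\quad\langle\lambda,p\rangle=h.
\end{equation}
Moreover, $U(w)$ is an open subset of $C$ on which these sections have no common zero.
\end{Lem}

\begin{proof}
Let $\Y_\lambda$ be the pullback of $Y$ by $x_v=t^{\lambda_v/N}$. It is flat, with normal generic fiber and reduced special fiber $Y_{\Supp\lambda}$. So it is normal. The components of its special fiber lie in $B$, since $\omega$ is a generator along them. By flatness,
\[
\RR_m^{(\lambda,h)}:=\sum_{\langle\lambda,p\rangle\ge h}F^{mp}\RR_m=t^{mh}H^0(\Y_\lambda,\OO(m)).
\]
This module is therefore cut out by the valuations of those components.

Next, $\RR^\Lambda_m$ is the $T$-invariant part of $\mathfrak j_\Omega A_{S,m}$. Here $\mathfrak j_\Omega\subset\OO(\A)[1/t]$ is spanned by the monomials $x^{Nmp}$ with $p\in\Omega$. The module $A_{S,m}$ is flat over $\OO(\A)$, so this operation commutes with finite intersections. Hence $\RR^\Lambda=\bigcap\RR^{(\lambda,h)}$, and $\X^\Lambda$ is an envelope.

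For a vertex $w$, choose the pair $(\lambda,h)$ that imposes the strongest condition at $w$. The image of $\RR^\Lambda$ in the ring of $C$ is the ring of $E_w$, and it is spanned by \eqref{tight}.

For $x\in U(w)$, choose $s\in\RR^\Lambda$ that is nonzero at $x$ and vanishes on all lc centers other than $E_w$. It satisfies all the other valuative conditions strictly. So $\RR^\Lambda$ and $\RR^{(\lambda,h)}$ have the same localization at $s$. This identifies a neighborhood of $x$ with an open subset of $\Y_\lambda$. Some summand of $s$ of the form \eqref{tight} is nonzero at $x$.
\end{proof}

In the absolute case put $I=S$ and $\sigma=B$, and let $Z^\circ$ be the closed point. In the relative case fix an lc center $Z$ of $V$, and put $\sigma=\sigma_Z$ and $I=S\cap\sigma_Z$. Over $Z^\circ$, the $x_u$ with $u\notin I$ are units.

Choose finitely many rational linear forms $\langle\xi_j,p\rangle-c_jm$ such that, for every $y\in Y_I$ over $Z^\circ$, the cone $\Pi(y)$ is defined by sign conditions on them. Here $\xi_j\in\Q^I$ has coordinate sum zero. A \emph{cluster on $I$} is a set of the form
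\[
\Bigl\{(\lambda_0,h_0)+\epsilon\sum_j a_j(\xi_j,c_j)\ \Big|\ a_j\in\{0,1\}\Bigr\},
\]
where $\Supp\lambda_0=I$ and $\epsilon>0$ is small.

\begin{Prop}\label{cluster}
Assume that $I$ is rich and that $\Lambda$ contains a cluster on $I$. Let $w$ be a vertex of $\X^\Lambda$ that comes from this cluster. In the relative case, assume also that $U(w)$ lies over $Z^\circ$ and that $Z$ lies in a component of toric type. Then $E_w$ is of toric type.
\end{Prop}

\begin{proof}
Let $T_1$ be the effective quotient of the torus acting on $C$. By richness, $\dim T_1\ge\dim\sigma$. Over $Z^\circ$, the pairs whose support is not contained in $I$ impose no condition. So the ring of $E_w$ over $Z^\circ$ is the part of the ring of $C$ with weights in a subcone $P\subset\Pi_C$. This subcone has full dimension, since $E_w$ is birational to $C$.

Comparing $(\lambda,h)$ with its neighbors in the cluster shows that each form $\langle\xi_j,p\rangle-c_jm$ has constant weak sign on $P$. So all interior weights of $P$ have the same semistable locus $C^s$, on which the stabilizers are finite. The complement of $C^s$ in $E_w|_{Z^\circ}$ is a union of centers of toric valuations. Hence $U(w)\subset C^s$.

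Let $Q$ be the quotient of the normalization of $C^s$. It is projective over $Z^\circ$. The lc places of $\bar E_w$ centered over $Z^\circ$ are tangent directions of $\sigma$ at $w$. The toric ones already form a space of dimension $\dim T_1$, and an lc place of $Q$ would add one more dimension. So $\dim T_1=\dim\sigma$, the pair $Q$ is klt, and $U(w)=C^s$. This finishes the absolute case.

In the relative case, $Q$ represents the source of $Z$. So it is crepant birational to the pair $Q_0$ of Lemma \ref{toric}, and both are projective over $\tilde Z^\circ$. There are only finitely many exceptional divisors over $Q_0$ of log discrepancy at most $1$, so they are $T'$-invariant. Take an equivariant resolution $\tilde Q\to Q_0$ on which they all appear. Then $\tilde Q\dashrightarrow Q$ is a birational contraction. The pullback of a relatively ample divisor of $Q$ is linearly equivalent to an invariant divisor. So $T'$ acts on its relative section ring, and hence on $Q$. The stabilizers are finite and the quotient is projective, as this holds on $\tilde Z^\circ$.

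Finally, $U(w)=\Spec_Q\bigoplus_\chi\OO(\lfloor D_\chi\rfloor)$, where the $\Q$-divisor $D_\chi$ depends linearly on the character $\chi$ of $T_1$ \cite{AH}. The fractional parts are supported on the boundary of $Q$, which is $T'$-invariant. After linear equivalences for a basis of characters, all $D_\chi$ are invariant. So the $d$-dimensional torus $T_1\times T'$ acts on $U(w)$ as required.
\end{proof}

\section{Construction of the dlt model}\label{sec.ind}

Let $\pi\colon B\to\R^J$ be given by finitely many vertical $\Q$-Cartier divisors on a minimal model $\X$. Let $c(\pi)$ be the largest dimension of a fiber of $\pi$. We call $(\X,\pi)$ \emph{prepared} if
\begin{itemize}
\item every lc center is $e$-affine, and
\item for every lc center $Z$, either $\pi$ has finite fibers on $\sigma_Z$, or $Z$ lies in a component of toric type.
\end{itemize}

\begin{Prop}\label{induction}
Let $(\X,\pi)$ be prepared.
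\begin{enumerate}
\item If $c(\pi)>0$, there is a prepared $(\X'',\pi'')$ with $c(\pi'')<c(\pi)$, where $\X''$ is a modification of $\X$.
\item If $c(\pi)=0$, then $\X$ has a good modification whose lc centers are all $e$-affine and whose cells form a simplicial complex.
\end{enumerate}
\end{Prop}

\begin{proof}
Throughout, $Z$ denotes an lc center of $\X$.

\step{Step 1. An auxiliary good model.}
For $1\le l\le d$, let $\mathfrak a_l$ be the ideal of the union of the $Z$ with $\dim\sigma_Z\ge l$. Put $g_l(v)=v(\mathfrak a_l)$ on $B$. On $\sigma_Z^\circ$, this function is zero if $\dim\sigma_Z<l$ and positive otherwise.

By Lemma \ref{good}, take successive modifications with polarizations $g_d,\dots,g_1$. Then take a good modification $\X^0$ of the last one, with polarization $g_*$. We require that its cells form a simplicial complex, and that its vertices include a rich set for each $\sigma_Z$. For $1\ll M_1\ll\dots\ll M_d$, the function
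\[
g^0=g_*+\textstyle\sum_l M_lg_l
\]
is a polarization of $\X^0\to\X$.

Let $\X'$ be the barycentric subdivision of $\X^0$, with polarization $g^1$ and vertex set $S$. Let $Y$ be the family for $S$ over $V=\X$. These do not depend on the $M_l$.

A positive combination of $g_l,\dots,g_d$ is an effective divisor that is anti-nef over $\X$, and its support maps onto $V(\mathfrak a_l)$. By the negativity lemma, its support is the whole preimage of $V(\mathfrak a_l)$. That preimage is thus a union of components. It follows that
\begin{equation}\label{over}
\text{each open stratum of $\X'$ lies over an open stratum of $\X$.}
\end{equation}

\step{Step 2. Choice of the $M_l$.}
We omit the coordinate $m$ from the cones $\Pi(y)$. We claim that the $M_l$ can be chosen so that the following holds.
\begin{itemize}
\item[$(*)$] Let $I=S\cap\sigma_Z$, $v\in S\cap\sigma^\circ_Z$ and $y\in Y_I$. Suppose that $\Pi(y)$ contains a rational $p$ with $p\ge g^0-2$ on $S$ and $p_v\le g^0(v)+2$. Then $y$ lies over $Z^\circ$.
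\end{itemize}
The point $y$ lies over $Z$. Suppose that it lies over an lc center $Z_1\subsetneq Z$, and put $l=\dim\sigma_{Z_1}>\dim\sigma_Z$.

First, $g_l|_S\notin\Pi(y)$. Indeed, an element $s\in F^{mg_l}$ is a regular function that vanishes on $Z_1$. Since $g_l=0$ on $I$, the element $\tilde s$ differs from $s$ by a unit at $y$.

Next, take $s\in F^{mp}$ with $\tilde s(y)\neq0$. Then $u(s)=mp_u$ for $u\in I$. By (F4), applied at the generic point of $Z$, the numbers $|p_u|$ for $u\in I$ are bounded in terms of $g^0|_I$. That restriction does not involve $M_l,\dots,M_d$.

For $u\notin I$ we have $x_u(y)=1$, so we may lower $p_u$ freely within $\Pi(y)$. Hence the distance from $M_lg_l|_S$ to $\Pi(y)$ has a bound independent of $M_l,\dots,M_d$. This is impossible for large $M_l$. There are finitely many cones $\Pi(y)$, so choosing $M_1,M_2,\dots$ in turn proves the claim.

Now perturb $g^0$ slightly, so that its values at the vertices of $\X^0$ are general. Then $(*)$ still holds with $1$ in place of $2$.

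\step{Step 3. The locus of maxima.}
Put
\[
\Sigma=\bigcup_{Z,\eta}\Max(g^0,Z,\eta).
\]
This is a subcomplex for $\X^0$, and it contains the vertices of $\X$. By Lemma \ref{localmax},
\begin{equation}\label{fin}
\sigma_Z\subset\Sigma\quad\text{whenever $\pi$ has finite fibers on }\sigma_Z.
\end{equation}
Since $g^0$ is general, the vertices of each $\Max(g^0,Z,\eta)$ have affinely independent images under $\pi$. So $\pi$ is injective on each simplex $\tau_0$ of $\Sigma$. By tilting $\eta$, we see that $\tau_0=\Max(g^0,Z,\eta_0)$ for some rational $\eta_0$, where $\tau_0^\circ\subset\sigma_Z^\circ$.

Let $G$ be the divisor on $\X'$ with value $0$ on $S\cap\Sigma$ and value $1$ on $S\setminus\Sigma$. Subcomplexes become full after barycentric subdivision, so $\Sigma$ is the zero set of $G$ on $B$. Put $g'=g^0+\epsilon g^1$. For $0<\alpha\ll\epsilon\ll1$ and $|a|\le2\alpha$, the functions $g'+aG$ are polarizations of $\X'\to\X$, and the following hold.
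\begin{itemize}
\item[(a)] $\Max(g'+aG,Z,\eta)\subset\Sigma$ for all $Z$ and $\eta$.
\item[(b)] Each simplex $\tau\subset\Sigma$ of $\X'$ equals $\Max(g',Z,\eta)$ for some rational $\eta$, where $\tau^\circ\subset\sigma_Z^\circ$.
\end{itemize}
For (a), note that the points $(\pi(v),g^0(v))$ with $v\in(S\cap\sigma_Z)\setminus\Sigma$ lie strictly below the upper convex hull of $(\pi,g^0)(\sigma_Z)$. This survives small perturbations. For (b), let $\tau^\circ\subset\tau_0^\circ$. Since $\pi$ embeds $\tau_0$, some function $g^1-\langle\eta_1,\pi\rangle$ attains its maximum over $\tau_0$ exactly on $\tau$. Take $\eta=\eta_0+\epsilon\eta_1$.

If $c(\pi)=0$, then $\Sigma=B$ by \eqref{fin}. By (b) and \eqref{over}, Lemma \ref{flat} applies to every lc center of $\X'$, with $D=\text{const}+\langle\eta,\pi\rangle-g'$. This proves (2). From now on we assume $c(\pi)>0$.

\step{Step 4. Replacing the vertices outside $\Sigma$.}
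Define $\Lambda$ as follows. For $v\in S\cap\Sigma$, take the pair $(e_v,g'(v))$. For $v\in S\setminus\Sigma$ with $v\in\sigma_Z^\circ$, take a cluster on $S\cap\sigma_Z$ very close to $(e_v,g'(v))$. Put $\X''=\X^\Lambda$, with polarization $g''$. If the clusters are close enough, then
\begin{equation}\label{sand}
\RR^{g'+\alpha G}\subset\RR^\Lambda\subset\RR^{g'-\alpha G},
\qquad\text{hence}\qquad g'-\alpha G\le g''\le g'+\alpha G.
\end{equation}
The first inclusion holds because $(g'+\alpha G)|_S\in\Omega$.

For the second, let $s\in\RR^\Lambda_m$. Suppose that $v(s)<m(g'(v)-\alpha)$ for some $v\in S\setminus\Sigma$, with $v\in\sigma_Z^\circ$. We have $u(s)\ge mg'(u)$ at the vertices $u$ of $\X$. So (F4) bounds $u(s)/m$ from above for $u\in S\cap\sigma_Z$, independently of $s$ and $\Lambda$. Then $\sum\lambda_uu(s)<mh$ for all $(\lambda,h)$ in the cluster of $v$, a contradiction.

By (a) and \eqref{sand},
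\begin{equation}\label{samemax}
\Max(g'',Z,\eta)=\Max(g',Z,\eta)\subset\Sigma.
\end{equation}

\step{Step 5. The new components are of toric type.}
Call a vertex $w$ of $\X''$ \emph{new} if $w\notin S\cap\Sigma$. It comes from the cluster of some $v\in\sigma_Z^\circ\setminus\Sigma$. By \eqref{fin} and preparedness, $Z$ lies in a component of toric type.

Let $y\in U(w)$, and take a section \eqref{tight} that is nonzero at $y$. For $u\in I=S\cap\sigma_Z$ we have $u(s)=mp_u$. The other coordinates of $p$ can be raised as far as $s$ allows, without making $\tilde s$ vanish at $y$. By \eqref{sand}, we may thus assume that $p\ge g'-\alpha$ on $S$. The equation $\langle\lambda,p\rangle=h$ then gives $p_v\le g^0(v)+1$. So $y$ lies over $Z^\circ$ by $(*)$.

By Proposition \ref{cluster}, $E_w$ is of toric type. By Lemma \ref{toric}, all lc centers contained in it are $e$-affine.

\step{Step 6. The other lc centers.}
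All rings between $\RR^{g'+\alpha G}$ and $\RR^{g'-\alpha G}$ have the same localization at an element of $\RR^{g'+2\alpha G}$. On $\X'$, polarized by $g'$, the nonvanishing loci of these elements cover exactly $\X'\setminus\Supp G$. So there is an open immersion
\[
\X'\setminus\Supp G\hookrightarrow\X''.
\]
We claim that its image is the complement of the new components.

Let $x\in\X''_0$ lie on no new component, and let $\nu$ be a valuation centered at $x$. Choose $s\in\RR^{g'-2\alpha G}_m$ with $\nu(s)=m(g'-2\alpha G)(\nu)$. Since $g''=g'$ on $S\cap\Sigma$, the element $s$ is a regular section of $\OO_{\X''}(m)$ near $x$. Hence
\[
\nu(s)\ge mg''(\nu)\ge m(g'-\alpha G)(\nu).
\]
This forces $G(\nu)=0$, which proves the claim.

So an lc center $Z''$ contained in no new component has the same cell and the same open stratum as an lc center of $\X'$, and that cell is a simplex $\tau\subset\Sigma$. In particular, $\pi$ has finite fibers on it. By \eqref{over}, (b) and \eqref{samemax}, Lemma \ref{flat} applies with $D=\text{const}+\langle\eta,\pi\rangle-g''$. So $Z''$ is $e$-affine. Therefore $(\X'',\pi'')$ is prepared, where $\pi''=(\pi,g'')$.

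\step{Step 7. The fiber dimension drops.}
Suppose that $\pi''$ has a fiber of dimension $c(\pi)$. Since $\pi''$ is rational piecewise affine, we may take this fiber over a rational point. Near a general rational point $b$ of a top-dimensional piece, it coincides with the fiber of $\pi$. So $g''$ is locally constant on the fiber of $\pi$ at $b$. By Lemma \ref{localmax} and \eqref{samemax}, we get $b\in\Sigma$. But a fiber of $\pi$ meets $\Sigma$ in finitely many points, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
In the absolute case, take a rich set $S$ and let $\Lambda$ be a single cluster on $S$. The model $\X^\Lambda$ carries an ample extension of $L$. By Proposition \ref{cluster}, all its components are of toric type. By Lemma \ref{toric}, it is prepared for the constant map $\pi$.

Apply Proposition \ref{induction}(1) at most $d$ times, and then apply (2). We obtain a good model whose lc centers are all $e$-affine. A suitable subdivision is dlt, and by Lemma \ref{flat} its lc centers are still $e$-affine. Modifications preserve the existence of an ample extension of $L$.
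\end{proof}

\section{The galaxy and its Stein projection}\label{sec.gal}

\subsection{The fibers over the skeleton}

Let $\X_1$ be the model just constructed. Enumerate the integer linear combinations of the functions $E_v$ on $B$. Let $\X_{i+1}$ be a dlt subdivision of $\X_i$, over a base change of degree divisible by $i$, in which the zero set of the $i$-th combination is a subcomplex. The transition maps are toroidal over the snc loci. So the limit is a galaxy model in the sense of \cite{Od}. All lc centers of all the $\X_i$ are $e$-affine.

\begin{proof}[Proof of Theorem \ref{main}(1),(2)]
For a point $(x_i)\in X_\infty$, the cells of the open strata containing the $x_i$ decrease to the single point $f_{tr}((x_i))$. Hence
\[
f_{tr}^{-1}(b)=\varprojlim Z_i,
\]
where $Z_i$ is the center of $b$ on $\X_i$. This is a limit of irreducible varieties along proper surjections, so it is irreducible.

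For large $i$, the point $b$ is interior to a simplex of dimension $r(b)$. Then $\dim Z_i=n-r(b)$, and the preimage of $Z_i^\circ$ in $Z_{i+1}$ is $Z_{i+1}^\circ$. By the local description in \S\ref{sec.good}, the map $Z^\circ_{i+1}\to Z_i^\circ$ is finite and birational. It is an isomorphism, since $Z_i^\circ$ is normal.

So $U(b):=Z_i^\circ$ is a dense open subset of the fiber. By adjunction it is the klt locus of a dlt log Calabi-Yau pair. Since $Z_i$ is $e$-affine, $\cd U(b)\le e$.
\end{proof}

\subsection{The Stein property}

On the Berkovich space, the composite of specialization and $f_{tr}$ is the retraction $\rho$ attached to $\X_1$ in \cite{NXY}. It is characterized by $\rho(x)(E_v)=x(E_v)$ for all vertices $v$ of $\X_1$.

\begin{proof}[Proof of Theorem \ref{main}(3) and Corollary \ref{cor}]
Assume $e=0$. Let $b$ be interior to the simplex of $\X_1$ with vertex set $I$, and put $Z=\bigcap_{v\in I}E_v$. The variety $Z$ is normal and $0$-affine. Taking a norm, we obtain an ample $\HH$ on $\X_1$ and a section of $\HH|_Z$ with zero set $Z\setminus Z^\circ$. The divisor of this section is $D|_Z$, where $D$ is an effective combination of the $E_u$ with $u\notin I$.

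After taking powers, we may assume the following. The divisor $D$ is Cartier. The section lifts to $\theta\in H^0(\X_1,\HH)$. For some $\delta>0$, the sheaves $\HH(-\delta NE_v)$ with $v\in I$ are very ample line bundles.

For $x\in X^{an}$, write $x_v=x(NE_v)$ for the barycentric coordinates of $\rho(x)$. Let $F(x)\in[0,\infty]$ be the value of $\theta$ in a local trivialization of $\HH$. Near $Z$, the section $\theta$ agrees with a local equation of $D$ modulo the ideal $I_Z$. Hence
\begin{equation}\label{FD}
\min\{F(x),x(I_Z)\}=\min\{x(D),x(I_Z)\}.
\end{equation}
By the Nullstellensatz, $x(I_Z)\ge c\min_{v\in I}x_v$ for some $c>0$. For $\epsilon>0$ put
\begin{align*}
B_\epsilon&=\{y\in B\mid\delta(y_v-b_v)-y(D)>-\epsilon\text{ for all }v\in I\},\\
W_\epsilon&=\{x\in X^{an}\mid\delta(x_v-b_v)-F(x)>-\epsilon\text{ for all }v\in I\}.
\end{align*}
The sets $B_\epsilon$ form a basis of open neighborhoods of $b$.

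On either $W_\epsilon$ or $\rho^{-1}(B_\epsilon)$ we have $x_v>b_v-\epsilon/\delta$ for $v\in I$. So $x(I_Z)>\epsilon$ there, once $\epsilon$ is small. Moreover, $\sum_{v\in I}(x_v-b_v)\le0$. Adding the defining inequalities gives $F(x)<\epsilon$ on the first set and $x(D)<\epsilon$ on the second. By \eqref{FD}, we get $F(x)=x(D)$ on both. Therefore
\[
\rho^{-1}(B_\epsilon)=W_\epsilon.
\]

Let $s_{v,j}$ be a basis of $H^0(\X_1,\HH(-\delta NE_v))$. Then $\min_jx(s_{v,j}/\theta)=\delta x_v-F(x)$. The functions $s_{v,j}/\theta$ embed $\{\theta\ne0\}\subset X$ as a closed subvariety of an affine space. The set $W_\epsilon$ is the intersection of this subvariety with the open polydisc
\[
|s_{v,j}/\theta|<\exp(\epsilon-\delta b_v).
\]
The same argument, with $\epsilon=0$ and weak inequalities, identifies $\rho^{-1}(b)$ with a closed subvariety of a closed polydisc. So this fiber is affinoid.

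Coherent sheaves have no higher cohomology on closed subvarieties of open polydiscs \cite{Kie}. This gives Corollary \ref{cor}.
\end{proof}

\end{document}
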